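\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\jn}{\langle\nabla\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Soliton resolution with radiation]{Soliton resolution with radiation for the one-dimensional Klein--Gordon equation with degenerate damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation
\begin{align*}
\partial_t^2u-\partial_x^2u+u+a(u)\partial_tu-|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R,
\end{align*}
where $p>5$ and the damping coefficient $a$ is positive except at $u=0$. It may be arbitrarily small and may vanish to infinite order at $0$, so free waves survive. We prove that every global finite energy solution is asymptotic, in the energy norm and as $t\to\infty$, to the sum of a free Klein--Gordon wave and finitely many solitary waves. No assumption is made on size, symmetry or spatial decay. The solitary waves have alternating signs and follow an explicit logarithmic law that does not depend on the radiation. Conversely, every number of solitary waves occurs together with a dense set of free waves. The description of the solitary waves holds for all $p>2$.
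\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns the focusing Klein--Gordon equation with an amplitude dependent damping,
\begin{align}\label{DNKG}\tag{DNKG}
\partial_t^2u-\partial_x^2u+u+a(u)\partial_tu-f(u)=0,\qquad f(u)=|u|^{p-1}u,\quad p>2,
\end{align}
for real-valued $\vec u=(u,\partial_tu)$ in $\cH=H^1(\R)\times L^2(\R)$. A solution is called \emph{global} if it belongs to $C([T_0,\infty);\cH)$ for some $T_0$. Throughout the paper we assume
\begin{itemize}
\item[(A1)] $a$ is even and locally Lipschitz, and $a(u)>0$ for $u\neq0$;
\item[(A2)] $a(u)\lesssim1+|u|^{\bar q}$ for some $0\le\bar q<p-1$.
\end{itemize}
For the results on scattering we also assume
\begin{itemize}
\item[(A3)] $p>5$, and $a(u)\lesssim|u|^q$ on $[-1,1]$ for some $q>4$.
\end{itemize}
When $p>5$, all three conditions hold for $a(u)=\alpha|u|^q$ with $4<q<p-1$, and for $a(u)=\alpha e^{-1/u^2}$, with any $\alpha>0$.

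With $F(u)=|u|^{p+1}/(p+1)$, the energy $E(\vec u)=\frac12\|\vec u\|_\cH^2-\int F(u)$ satisfies
\begin{align}\label{energy}
\frac{d}{dt}E(\vec u(t))=-D(t),\qquad D(t)=\int a(u)(\partial_tu)^2dx.
\end{align}
The nonzero stationary solutions in $H^1$ are the translates of $\pm Q$, where
\begin{align*}
Q(x)=\Big(\frac{p+1}{2\cosh^2(\frac{p-1}2x)}\Big)^{\frac1{p-1}}=c_Qe^{-|x|}+O(e^{-2|x|}),\qquad c_Q=(2p+2)^{\frac1{p-1}}.
\end{align*}
We write $U(t)$ for the unitary group on $\cH$ of the free equation $\partial_t^2u-\partial_x^2u+u=0$.

The soliton resolution conjecture predicts that a global solution splits into solitary waves and a free wave. For constant $a>0$, C\^ote, Martel and Yuan \cite{CMY} proved a resolution of all global solutions, and Ishizuka \cite{I1} obtained one in the presence of a delta potential. In both works the linear flow decays exponentially. Hence the free wave is always zero, and one only has to study a small neighborhood in $\cH$ of sums of solitary waves. Under (A3) the linearization at $0$ is the undamped equation, and the solitary waves have to be analyzed in the presence of radiation of arbitrary size.

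\subsection{Main results}
Put
\begin{align*}
\mu=\int a(Q)(Q')^2dx,\qquad\kappa=\frac{2c_Q^2}{\mu},\qquad\gamma_k=\frac{k(K-k)}{2\kappa}.
\end{align*}
For $K\ge1$ and $1\le k\le K$ let
\begin{align}\label{ell}
\ell_k(t)=\Big(k-\frac{K+1}2\Big)\log t+\tau_k,\qquad e^{-(\tau_{k+1}-\tau_k)}=\gamma_k,\quad\sum_{k=1}^K\tau_k=0,
\end{align}
where the middle relation is required for $k<K$. For $\sigma=\pm1$ and $x_*\in\R$ we set
\begin{align*}
R_*(t,x)=\sigma\sum_{k=1}^K(-1)^kQ(x-x_*-\ell_k(t)),
\end{align*}
and $R_*=0$ if $K=0$.

\begin{theorem}\label{main}
Assume \textup{(A1)--(A3)}. For every global solution $\vec u$ of \eqref{DNKG} there exist $K\ge0$, $\sigma=\pm1$, $x_*\in\R$ and $\vec\varphi\in\cH$ such that
\begin{align}\label{resolution}
\lim_{t\to\infty}\big\|\vec u(t)-(R_*(t),0)-U(t)\vec\varphi\,\big\|_\cH=0.
\end{align}
\end{theorem}

The next theorem shows that solitary waves and radiation coexist, and that neither is restricted in size.

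\begin{theorem}\label{existence}
Assume \textup{(A1)--(A3)}. For every $K\ge0$ and $\sigma=\pm1$, the set of $\vec\varphi$ such that \eqref{resolution} holds for some global solution and some $x_*$ is dense in $\cH$.
\end{theorem}

The description of the solitary waves does not need (A3). In particular, it covers the cubic equation.

\begin{theorem}\label{uniform}
Assume $p>2$, \textup{(A1)} and \textup{(A2)}. For every global solution $\vec u$ of \eqref{DNKG} there exist $K\ge0$, $\sigma=\pm1$ and $x_*\in\R$ such that, for every $L>0$,
\begin{align*}
\lim_{t\to\infty}\Big(\|u(t)-R_*(t)\|_{L^\infty}+\sum_{k=1}^K\|\vec u(t)-(R_*(t),0)\|_{(H^1\times L^2)(|x-\ell_k(t)|<L)}\Big)=0.
\end{align*}
\end{theorem}

\begin{remark}
Condition (A2) is used only to prove that global solutions are bounded in $\cH$. For bounded solutions it can be dropped.
\end{remark}

\begin{remark}
The law \eqref{ell} is the one found in \cite{CMY} for constant damping. It is not obvious that it survives. The force between neighboring solitary waves is of size $1/t$, while a free wave of finite energy has no decay rate. We show that the total impulse of the radiation on each solitary wave is finite.
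\end{remark}

\begin{remark}
We do not prove the conjecture for $a\equiv0$. The damping, however weak, slows down the solitary waves, so no wave with nonzero asymptotic speed appears in \eqref{resolution}. We also do not know whether every $\vec\varphi\in\cH$ is attained in Theorem \ref{existence}.
\end{remark}

The proof has three parts. First, finite dissipation gives a decomposition whose remainder is small in $L^\infty$, though not in $\cH$ (Section 3). Second, we prove that the energy of this remainder near the solitary waves is integrable in time (Section 4). The dissipation controls $\partial_tu$ on the cores of the waves, an elliptic estimate then controls the remainder there, and a virial identity extends the control to the tails. No information on internal modes or resonances is needed. This reduces the motion of the centers to an ODE with integrable errors.

Third, we prove scattering (Section 5). The obstacle is the threshold resonance of the free operator on the line: a localized source in $L^2_t$ does not give Strichartz bounds. We cut the remainder at the outermost solitary wave and reflect it oddly, which cancels the resonance. The reflection point drifts like $\log t$, so sources that are $n$ dyadic generations old lose a power of $n$. Dispersion gains $2^{-cn}$ and absorbs the loss. A monotonicity formula then prevents energy from accumulating at zero frequency.

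\subsection{Previous results}
For constant damping, Feireisl \cite{F} obtained a decomposition along sequences of times, and Burq, Raugel and Schlag \cite{BRS} proved convergence of global radial solutions in higher dimensions. They later treated radial solutions with a damping that tends slowly to zero in time \cite{BRS2}. Besides \cite{CMY,I1}, we refer to \cite{CMYZ,IN,I2,I3} for the dynamics of several solitary waves. None of these asymptotic descriptions contains a free wave. Degenerate damping terms such as $|u|^q\partial_tu$ have been studied in connection with existence and blow-up on bounded domains; see \cite{BLR}.

For the undamped Klein--Gordon equation, Nakanishi \cite{N} proved scattering on the line in the defocusing case for $p>5$. In the focusing case, the global dynamics is classified for energies slightly above that of the ground state \cite{NS,KNS}, where \cite{KNS} concerns even solutions on the line. Chen and Jendrej \cite{CJ1,CJ2} analyzed small perturbations of multi-solitons with distinct velocities in three dimensions. Resolutions with both radiation and several solitons are known for the radial energy-critical wave equation \cite{DKM,JL} and for integrable models, for example the Benjamin--Ono equation \cite{GGM}. We know of no earlier theorem for a non-integrable Klein--Gordon equation that describes all global solutions, without symmetry, and in which both components occur.

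Several of our tools come from earlier work. The bound on global solutions combines ideas of Cazenave \cite{C} and of Georgiev and Todorova \cite{GT}. The form of the virial identity and the inequality \eqref{KMM} are due to Kowalczyk, Martel and Mu\~noz \cite{KMM}. The interaction estimates are from \cite{CMY}. The limiting ODE was analyzed in \cite{MZ,CMY}, and the topological argument of Section 6 is the usual one for unstable solitary waves, as in \cite{CMY}. Lemma \ref{odd} is a variant of the local smoothing estimate of \cite{KPV}.

\section{Local well-posedness and uniform bound}

\subsection{The Cauchy problem}
The map $(u,v)\mapsto(0,f(u)-a(u)v)$ is Lipschitz on bounded subsets of $\cH$. By \cite[Chapter 4]{CH}, \eqref{DNKG} is locally well-posed in $\cH$, a solution continues as long as it stays bounded, and $H^2\times H^1$ regularity persists. The differential identities below are justified by approximation. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ scalar product.

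\subsection{Uniform bound on global solutions}

\begin{proposition}\label{bound}
Every global solution is bounded in $\cH$. Consequently $D$ is integrable in time.
\end{proposition}

\begin{proof}
We may take $T_0=0$. Set
\begin{align*}
e(t)=\int_0^tD,\qquad W=1+\|\vec u\|_\cH^2+\|u\|_{L^{p+1}}^{p+1}+e,\qquad y=\langle u,\partial_tu\rangle.
\end{align*}
Adding and subtracting $\frac{p+3}2E(\vec u)$ in the expression of $y'$, we find
\begin{align}\label{yp}
y'\ge cW-C-D^{1/2}\Big(\int a(u)u^2\Big)^{1/2}.
\end{align}
By (A2), $\int a(u)u^2\lesssim W$. Hence, for $C_0$ large and new constants, $\Phi=y+C_0e$ satisfies $\Phi'\ge cW-C$ and $|\Phi|\lesssim W$. It follows that $\Phi$ is bounded below, and that either $\Phi$ is bounded or $W\gtrsim\Phi\gtrsim e^{c't}$ for large $t$.

Suppose the second case occurs. For $L$ large, the energy in $\{|x|>L+t\}$ is initially small, and it is nonincreasing as long as $|u|$ is small there. By continuity, $\vec u$ stays small in $H^1\times L^2$ of this region. H\"older's inequality in $\{|x|\le L+t\}$ gives
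\begin{align*}
\int a(u)u^2\lesssim(1+t)W^{\frac{\bar q+2}{p+1}},\qquad|y|\lesssim(1+t)^{\frac12}W^{\frac12+\frac1{p+1}}.
\end{align*}
Choose $\gamma>0$ such that both powers of $W$ are less than $1-\gamma$, and let $\Psi=(1+e)^{1-\gamma}+y$. By \eqref{yp} and the exponential growth of $W$, for large $t$,
\begin{align*}
\Psi'\ge cW-C-CW^\gamma\int a(u)u^2\ge\frac c2W,\qquad\Psi\lesssim W^{1-\gamma}.
\end{align*}
Thus $\Psi\to\infty$ and $\Psi'\gtrsim\Psi^{1/(1-\gamma)}$, which is impossible on a half-line.

Therefore $\Phi$ is bounded and $\sup_t\int_t^{t+1}W<\infty$. The Sobolev inequality on $(t,t+1)\times\R$ bounds $\int_t^{t+1}\|u\|_{L^{2p}}^{2p}$. Since $\frac d{dt}\|\vec u\|_\cH^2\le\|u\|_{L^{2p}}^{2p}+W$, the solution is bounded. The last assertion follows from \eqref{energy}.
\end{proof}

\section{Soliton resolution in the uniform norm}

\subsection{Local limits}

\begin{lemma}\label{limits}
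Let $\vec u$ be global, $t_n\to\infty$ and $x_n\in\R$. A subsequence of $u(t_n,x_n+\cdot)$ converges locally uniformly to $0$ or to a translate of $\pm Q$.
\end{lemma}

\begin{proof}
By Proposition \ref{bound}, the functions $u_n=u(t_n+\cdot,x_n+\cdot)$ are uniformly H\"older continuous in $(t,x)$. A subsequence converges locally uniformly to some $V\in L^\infty_tH^1_x$. Since $D$ is integrable, $\sqrt{a(u_n)}\,\partial_tu_n\to0$ in $L^2_{\rm loc}(\R^2)$. Hence $\int_0^V\sqrt{a(s)}\,ds$ does not depend on $t$, and by (A1) neither does $V$. Passing to the limit in the equation gives $V''-V+f(V)=0$.
\end{proof}

\subsection{Modulation of the centers}
Fix $Z\in C_c^\infty(-1,1)$ with $\langle Z,Q'\rangle=1$. For signs $\sigma_1,\dots,\sigma_K$ and points $z_1<\dots<z_K$ we write
\begin{gather*}
Q_k=\sigma_kQ(\cdot-z_k),\qquad Z_k=\sigma_kZ(\cdot-z_k),\qquad R=\sum_{k=1}^KQ_k,\\
g_k=z_{k+1}-z_k,\qquad s_k=\sigma_k\sigma_{k+1},\qquad\Theta=\sum_{k=1}^{K-1}e^{-g_k},\qquad(\e,\eta)=(u-R,\partial_tu).
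\end{gather*}
Empty sums are zero.

\begin{definition}
Let $M,\delta>0$ and $J=[T,T')$ with $2\le T<T'\le\infty$. A solution satisfies (H) on $J$ if, for some $K$, some signs and some $z\in C^1(J;\R^K)$,
\begin{align}\label{H}\tag{H}
\|\vec u\|_\cH\le M,\qquad\|\e\|_{L^\infty}+\Theta\le\delta,\qquad\langle\e,Z_k\rangle=0\quad(1\le k\le K).
\end{align}
\end{definition}

\begin{proposition}\label{soft}
Every global solution satisfies \eqref{H} on some half-line, with $\|\e(t)\|_{L^\infty}+\Theta(t)\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $t_n\to\infty$. Suppose we have found mutually diverging sequences $x_n^1,\dots,x_n^j$ such that $u(t_n,x_n^i+\cdot)\to\pm Q$ locally uniformly. Subtract these $j$ waves from $u(t_n)$. If the difference does not tend to $0$ in $L^\infty$, then along a subsequence it stays away from $0$ at points $x_n$ that diverge from all the $x_n^i$. Lemma \ref{limits} produces one more wave. As $j\|Q\|_{L^2}^2\le\sup_t\|u(t)\|_{L^2}^2$, the process stops. Thus $u(t)$ is within $o(1)$, in $L^\infty$, of a sum of boundedly many waves whose gaps tend to infinity.

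If two such sums are close in $L^\infty$, they have the same number of terms, the same signs and nearby centers, as one sees by evaluating them at the centers. Since $u$ is continuous with values in $L^\infty$, the number and the signs are eventually constant. Near such a sum, the Jacobian of $z\mapsto(\langle u(t)-R,Z_k\rangle)_k$ is close to the identity. The implicit function theorem gives a locally unique zero $z(t)$, and it is $C^1$ because $u\in C^1_tL^2_x$.
\end{proof}

\section{Dynamics close to solitary waves}

In this section $\vec u$ satisfies \eqref{H} with $K\ge1$. Implicit constants depend only on $p$, $a$, $K$ and $M$, and $\delta$ is small in terms of these. In particular $\|(\e,\eta)\|_\cH\lesssim1$ and $\int_JD\lesssim1$.

\subsection{Basic estimates}
The operator $\mathcal L=-\partial_x^2+1-f'(Q)$ has exactly one negative eigenvalue, and its kernel is spanned by $Q'$; see \cite{CMY}. The remainder solves
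\begin{align}\label{system}
\partial_t\e=\eta+\sum_jz_j'\partial_xQ_j,\qquad\partial_t\eta=\partial_x^2\e-\e+G+N-a(u)\eta,
\end{align}
where $G=f(R)-\sum_kf(Q_k)$ and $N=f(R+\e)-f(R)$.

Fix $1<\theta<\min(p-1,\frac54)$. Let $\mathcal F_k=s_ke^{-g_k}-s_{k-1}e^{-g_{k-1}}$, where the terms with index $0$ or $K$ are omitted. Summing in $k$ shows that $\sum_k\mathcal F_k^2\gtrsim\Theta^2$. The interaction estimates of \cite[Section 3.1]{CMY}, together with $\int Q^pe^{-x}=2c_Q$, give
\begin{align}
\langle G,\partial_xQ_k\rangle&=-2c_Q^2\mathcal F_k+O(\Theta^\theta),\label{force}\\
E(R,0)&=KE(Q,0)-2c_Q^2\sum_ks_ke^{-g_k}+O(\Theta^\theta).\label{ER}
\end{align}
With $\omega=\frac1{10}\min(p-2,1)$, define
\begin{gather*}
\rho_k=\sech(\omega(x-z_k)),\qquad\rho=\sum_k\rho_k,\\
X=\int\rho^2\big(\e^2+(\partial_x\e)^2+\eta^2\big),\qquad Y=\int a(\e)(\partial_x\e)^2.
\end{gather*}
Since $f$ is $C^2$ and $a$ is locally Lipschitz,
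\begin{align}\label{pointwise}
|G|\lesssim\Theta\rho^{10},\qquad|N-f(\e)|\lesssim\rho^{10}|\e|,\qquad|a(u)-a(\e)|\lesssim\rho^{10}.
\end{align}
For $j\ne k$ we have $e^{-|x-z_j|-|x-z_k|}\lesssim\Theta^{3/4}\rho_k^2$. Hence, if $|h|\le e^{-|x-z_k|}$,
\begin{align}
|\langle N-f'(Q_k)\e,h\rangle|+|\langle(a(u)-a(Q_k))\eta,h\rangle|&\lesssim X+\Theta^{3/4}X^{1/2},\label{quad}\\
|\langle N-f'(Q_k)\e,h\rangle|&\lesssim\delta^{3/4}X^{1/2}.\label{quad2}
\end{align}

Let $\Omega_L=\bigcup_k\{|x-z_k|\le L\}$. If $\delta$ is small in terms of $L$, then $|u|\ge Q(L)/2$ on $\Omega_L$, so (A1) gives
\begin{align}\label{core}
\|\eta\|_{L^2(\Omega_L)}^2\le C_LD.
\end{align}
Differentiating the orthogonality conditions, we get $|z'|\lesssim\|\eta\|_{L^2(\Omega_1)}$. Therefore
\begin{align}\label{zp}
|z'|^2\lesssim\min(D,X).
\end{align}
Finally, put $P_k=\langle\eta,\partial_xQ_k\rangle$. From \eqref{system} and $\mathcal LQ'=0$,
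\begin{align}\label{Pk}
P_k'=\langle G+N-f'(Q_k)\e-a(u)\eta,\partial_xQ_k\rangle-z_k'\langle\eta,\partial_x^2Q_k\rangle.
\end{align}

\subsection{Local energy decay}

\begin{proposition}\label{LED}
We have $\int_J(X+Y+\Theta^2)\,dt\lesssim1$.
\end{proposition}

\begin{proof}
Fix $t\in J$, and denote by $[\,\cdot\,]$ the integral over $[T,t]$. All the functionals differentiated below are $O(1)$.

\emph{Step 1: the interaction.} By \eqref{force}, \eqref{quad2}, \eqref{zp} and \eqref{Pk},
\begin{align*}
(P_k\mathcal F_k)'=-2c_Q^2\mathcal F_k^2+O\big(\Theta(D^{1/2}+\delta^{3/4}X^{1/2}+\delta^{\theta-1}\Theta)\big).
\end{align*}
Summing in $k$ and integrating, we obtain
\begin{align}\label{step1}
[\Theta^2]\lesssim1+\delta[X].
\end{align}

\emph{Step 2: the damping far from the waves.} Let $A(s)=\int_0^sa$. On bounded sets, $A(s)^2\lesssim sA(s)$ and $|A(s)|\lesssim|s|$. We compute
\begin{align*}
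\frac d{dt}\int A(\e)\eta=-Y-\int\e A(\e)+\int a(\e)\eta\,\partial_t\e+\int A(\e)\big(G+N-a(u)\eta\big).
\end{align*}
By \eqref{pointwise} and \eqref{zp}, the third term is $O(D+X)$. The fourth is at most $\frac12\int\e A(\e)+C(D+X+\Theta^2)$. Thus
\begin{align}\label{step2}
[Y]\lesssim1+[X].
\end{align}

\emph{Step 3: the virial identity.} Fix $k$. Let $\psi=\int_{z_k}^x\rho_k$, $w=\rho_k^{1/2}\e$, and
\begin{align*}
I=\int\big(\psi\partial_x\e+\tfrac12\rho_k\e\big)\eta,\qquad X_1=\int\rho^3\e^2.
\end{align*}
The operator $\psi\partial_x+\frac12\rho_k$ is skew-symmetric. By \eqref{zp}, the terms of $I'$ containing $z'$ are $O(D^{1/2}X^{1/2})$. The linear terms give
\begin{align*}
-\int\rho_k(\partial_x\e)^2+\frac14\int(\partial_x^2\rho_k)\e^2=-\int(\partial_xw)^2+\frac{\omega^2}4\int\rho_k^3\e^2.
\end{align*}
By \eqref{pointwise}, the terms $G$, $N-f(\e)$ and $a(u)\eta$ contribute
\begin{align*}
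O\big(\Theta X^{1/2}+X^{1/2}X_1^{1/2}+D^{1/2}(X+Y)^{1/2}\big).
\end{align*}
The term $f(\e)$ contributes $\int\rho_k(\frac12\e f(\e)-F(\e))$, and we claim that
\begin{align}\label{KMM}
\int\rho_k|\e|^{p+1}\lesssim\delta^{p-1}\int(\partial_xw)^2.
\end{align}
Indeed, $\partial_x\big(\tanh(\omega(x-z_k))\rho_k^{(1-p)/2}\big)\ge\frac\omega2\rho_k^{(1-p)/2}$. Multiplying by $|w|^{p+1}$ and integrating by parts, we get $\int\rho_k|\e|^{p+1}\lesssim\int\rho_k^{1/2}|\e|^p|\partial_xw|$. The Cauchy--Schwarz inequality gives \eqref{KMM}.

Next, $\int\rho_kw^2\lesssim\int(\partial_xw)^2+\int_{|x-z_k|<1}w^2$, so that
\begin{align*}
\int\rho_k^2\big(\e^2+(\partial_x\e)^2\big)\lesssim\int(\partial_xw)^2+X_1.
\end{align*}
The component $\eta$ is recovered from
\begin{align*}
\frac d{dt}\int\rho^2\e\eta=\int\rho^2\eta^2+O\Big(\int\rho^2\big(\e^2+(\partial_x\e)^2\big)+(D^{1/2}+\Theta)X^{1/2}\Big).
\end{align*}
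We sum in $k$, integrate, and use \eqref{step1} and \eqref{step2}. This gives
\begin{align*}
[X]\lesssim1+[X]^{1/2}+\delta^{1/2}[X]+[X_1]+[X]^{1/2}[X_1]^{1/2},
\end{align*}
hence $[X]\lesssim1+[X_1]$. Since $\rho\lesssim e^{-\omega L}$ outside $\Omega_L$, we can fix $L\ge1$, independent of $\delta$, such that
\begin{align}\label{step3}
[X]\lesssim1+\sum_k[n_k^2],\qquad n_k=\|\e\|_{L^2(|x-z_k|<L)}.
\end{align}

\emph{Step 4: the cores.} For $g\in L^2(-L,L)$, extended by zero, let $\mathcal Tg\in H^2$ be the solution orthogonal to $Q'$ of
\begin{align*}
\mathcal L(\mathcal Tg)=g-\langle g,Q'\rangle Z.
\end{align*}
It exists because the right side is orthogonal to $Q'$. On each side of $[-L,L]$ it is a multiple of $Q'$, so $|\mathcal Tg|+|\partial_x\mathcal Tg|\lesssim\|g\|_{L^2}e^{-|x|}$. Let $g=\e(t,z_k+\cdot)|_{(-L,L)}$ and $h=(\mathcal Tg)(\cdot-z_k)$. By \eqref{core} and \eqref{zp}, $\|\partial_tg\|_{L^2}\lesssim D^{1/2}$. Hence
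\begin{align*}
|h|\lesssim n_ke^{-|x-z_k|},\qquad|\partial_th|\lesssim D^{1/2}e^{-|x-z_k|}.
\end{align*}
Since $\langle\e,Z_k\rangle=0$, we have $\langle\partial_x^2\e-\e+f'(Q_k)\e,h\rangle=-n_k^2$. Using \eqref{quad2},
\begin{align*}
\frac d{dt}\langle\eta,h\rangle=-n_k^2+O\big(D^{1/2}X^{1/2}+n_k(\delta^{3/4}X^{1/2}+\Theta+D^{1/2})\big).
\end{align*}
Therefore $[n_k^2]\lesssim1+[X]^{1/2}+\delta[X]$. For $\delta$ small, \eqref{step3} gives $[X]\lesssim1$, and we conclude by \eqref{step1} and \eqref{step2}.
\end{proof}

\subsection{Estimates of the centers}

\begin{proposition}\label{centers}
\begin{enumerate}
\item If the signs alternate and $|z_k(T)-\ell_k(T)|\le1$ for all $k$, then $|z_k-\ell_k|\lesssim1$ on $J$.
\item If $T'=\infty$ and $\Theta\to0$, then the signs alternate, $X\to0$, and there is $x_*$ such that $z_k-\ell_k\to x_*$ for all $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
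Let $y_k=z_k-\mu^{-1}\langle\eta+a(Q_k)\e,\partial_xQ_k\rangle$, so that $|y_k-z_k|\lesssim X^{1/2}\lesssim1$. By \eqref{system} and \eqref{zp},
\begin{align*}
\frac d{dt}\langle\e,a(Q_k)\partial_xQ_k\rangle=\langle a(Q_k)\eta,\partial_xQ_k\rangle+\mu z_k'+O(X+\Theta^\theta).
\end{align*}
Adding \eqref{Pk} and using \eqref{force} and \eqref{quad}, we get $y_k'=\kappa\mathcal F_k+O(X+\Theta^\theta)$. Put
\begin{align*}
r_k=y_{k+1}-y_k,\qquad m_k=s_ke^{-r_k}\quad(1\le k<K),\qquad m_0=m_K=0.
\end{align*}
Then $|m|\sim\Theta$ and $m_k=s_ke^{-g_k}+O(\Theta X^{1/2})$. Hence
\begin{align}\label{ode}
y_k'=\kappa(m_k-m_{k-1})+O(X+\Theta^\theta),\qquad r'=-\kappa\mathsf Cm+O(X+\Theta^\theta).
\end{align}
Here $\mathsf C$ is the $(K-1)\times(K-1)$ matrix with $2$ on the diagonal and $-1$ next to it. It is positive definite, and all entries of $\mathsf C^{-1}$ are positive. If $K=1$, only the first equation is present and $\Theta=0$.

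We first show that the errors are integrable. Let $\hat m_k=s_ke^{-(\theta-1)r_k}$, an increasing function of $m_k$, and let $\hat m_0=\hat m_K=0$. By homogeneity,
\begin{align*}
\hat m\cdot\mathsf Cm=\sum_{k=0}^{K-1}(\hat m_{k+1}-\hat m_k)(m_{k+1}-m_k)\gtrsim|m|^\theta.
\end{align*}
So \eqref{ode} gives $(\sum_k\hat m_k)'\ge c\Theta^\theta-CX$ for $\delta$ small. Therefore $h=X+\Theta^\theta$ satisfies $\int_Jh\lesssim1$. Also $(\sum_ky_k)'=O(h)$.

In case (2), $(\mathsf C^{-1}r)_k\to+\infty$ while $(\mathsf C^{-1}r)_k'=-\kappa m_k+O(h)$. This excludes $m_k>0$, so the signs alternate in both cases.

Let $\xi_k=r_k-(\ell_{k+1}-\ell_k)$, so that $m_k=-\gamma_ke^{-\xi_k}/t$. Since $\kappa\mathsf C\gamma=(1,\dots,1)$, the function $V=\xi\cdot\mathsf C^{-1}\xi$ satisfies
\begin{align*}
V'=-\frac{2\kappa}t\sum_k\gamma_k\xi_k(1-e^{-\xi_k})+O(hV^{1/2}).
\end{align*}
The sum is nonnegative, so $V^{1/2}(t)\le V^{1/2}(s)+C\int_s^th$ for $s<t$. This proves (1). In case (2), $V$ converges and the sum is integrable with respect to $dt/t$. Hence $\xi\to0$. As $\sum_ky_k$ converges, all $y_k-\ell_k$ have a common limit. Finally, \eqref{system} gives $|X'|\lesssim X+D+\Theta^2$. Thus $X$ and $X'$ are integrable, $X\to0$, and $y_k-z_k\to0$.
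\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
Apply Proposition \ref{soft}. If $K=0$, there is nothing more to prove. If $K\ge1$, take $T$ large and apply Proposition \ref{centers} (2). \qed

\section{Scattering of the remainder}

From now on we assume (A3), and we fix $r$ with $4<r<\bar r:=\min(p-1,q)$. In Sections 5.1--5.4, $\vec u$ satisfies \eqref{H} with $K\ge1$, and $|z_k-\ell_k|\le B$ on $J$. Constants and the smallness of $\delta$ may also depend on $B$. By Proposition \ref{LED},
\begin{align*}
\Gamma=(X+D+\Theta^2)^{1/2}\quad\text{satisfies}\quad\int_J\Gamma^2dt\lesssim1.
\end{align*}

\subsection{Cutting at the outermost waves}
Let $b(t)=\frac{K-1}2\log t$. Fix a smooth nondecreasing $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\begin{align*}
\chi_\pm=\chi(\pm x-b(t)),\qquad\chi_0=1-\chi_+-\chi_-,\qquad\vec w_*=\chi_*(\e,\eta)\quad(*=+,-,0).
\end{align*}

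\begin{lemma}\label{cut}
Each $\vec w=(w,v)=\vec w_*$ solves
\begin{align}\label{weq}
\partial_tw=v+S_1,\qquad\partial_tv=\partial_x^2w-w+\mathcal N+S_2,\qquad\mathcal N=f(w)-a(w)v,
\end{align}
where $\vec S=(S_1,S_2)$ vanishes outside the support of $\chi_*$, and
\begin{align}\label{Sbound}
\|\rho^{-2}\vec S\|_\cH+\|\rho\vec w\|_\cH\lesssim\Gamma,\qquad\|\mathcal N\|_{L^2}\lesssim\|w\|_{L^\infty}^{\bar r}.
\end{align}
\end{lemma}

\begin{proof}
By \eqref{system}, $S_1=\e\partial_t\chi_*+\chi_*\sum_jz_j'\partial_xQ_j$ and
\begin{align*}
S_2=\eta\partial_t\chi_*-2\partial_x\chi_*\partial_x\e-\e\partial_x^2\chi_*+\chi_*G+(\chi_*N-f(w))-(a(u)-a(w))v.
\end{align*}
Where $0<\chi_*<1$ we have $\rho\gtrsim1$. Elsewhere we use \eqref{pointwise} and \eqref{zp}. The bound on $\mathcal N$ follows from (A3).
\end{proof}

By reflection it suffices to treat $\vec w_+$ among the two exterior parts. In Sections 5.2 and 5.3, $\vec w=\vec w_+$ and $y=x-b(t)$. Then $\vec w$, $\vec S$ and $\mathcal N$ are supported in $\{y\ge0\}$, where $\rho\sim e^{-\omega y}$. Let $\jn=(1-\partial_x^2)^{1/2}$, $\Psi=\jn w+iv$ and $\mathcal S=\jn S_1+iS_2$. Then $\|\Psi\|_{L^2}=\|\vec w\|_\cH$, $w=\operatorname{Re}\jn^{-1}\Psi$, and
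\begin{align}\label{Psi}
\partial_t\Psi=-i\jn\Psi+i\mathcal N+\mathcal S,\qquad\|\langle y\rangle^3\mathcal S\|_{L^2}\lesssim\Gamma.
\end{align}

\subsection{Strichartz estimate}
Let $P_{\le\Lambda}$ be a smooth even frequency cutoff to $|\xi|\lesssim\Lambda$. We use the standard estimates
\begin{align}
\|e^{-it\jn}P_{\le\Lambda}g\|_{L^\infty}&\lesssim\Lambda^{3/2}|t|^{-1/2}\|g\|_{L^1}\qquad(\Lambda\ge1),\label{disp}\\
\|\jn^{-1}e^{-it\jn}g\|_{L^4_tL^\infty_x\cap L^\infty_{t,x}}&\lesssim\|g\|_{L^2};\label{Str}
\end{align}
see \cite{GV}. The first follows from van der Corput's lemma, and the second from the first by a $TT^*$ argument on each dyadic frequency.

\begin{lemma}\label{odd}
Let $I$ be a bounded interval, and let $g(s,\cdot)$ be odd about a fixed point $\zeta$ for all $s\in I$. Then $d(t)=\int_{I\cap(-\infty,t]}e^{-i(t-s)\jn}g(s)\,ds$ satisfies
\begin{align*}
\|d\|_{L^\infty_tL^2_x}+\|\jn^{-1}d\|_{L^4_tL^\infty_x}\lesssim\|\langle x-\zeta\rangle^2g\|_{L^2(I\times\R)}.
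\end{align*}
\end{lemma}

\begin{proof}
Take $\zeta=0$ and set $\tilde g(\tau,x)=\int_Ie^{is\tau}g(s,x)\,ds$. The Fourier transform of $\int_Ie^{is\jn}g(s)\,ds$ is a constant times $\int\sin(x\xi)\tilde g(\langle\xi\rangle,x)\,dx$. We have $\sin^2(x\xi)\langle\xi\rangle/|\xi|\lesssim\langle x\rangle$. By Minkowski's inequality, the substitution $\tau=\langle\xi\rangle$ and Plancherel's theorem in time,
\begin{align*}
\Big\|\int_Ie^{is\jn}g(s)\,ds\Big\|_{L^2}\lesssim\int\langle x\rangle^{1/2}\|g(\cdot,x)\|_{L^2(I)}\,dx\lesssim\|\langle x\rangle^2g\|_{L^2(I\times\R)}.
\end{align*}
The same holds on subintervals, which gives the first bound. The second follows from \eqref{Str} and the Christ--Kiselev lemma \cite{CK}, since $2<4$.
\end{proof}

\begin{proposition}\label{strichartz}
We have $\|w\|_{L^r(J;L^\infty)}+\|\mathcal N\|_{L^1(J;L^2)}\lesssim1$.
\end{proposition}

\begin{proof}
Fix $T_1\in J$. Let $I_j=[2^j,2^{j+1})\cap[T,T_1]$ and $\Gamma_j=\|\Gamma\|_{L^2(I_j)}$. By Duhamel's formula,
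\begin{align*}
\Psi=\Psi_0+\sum_ld_l,\qquad d_l(t)=\int_{I_l\cap[T,t]}e^{-i(t-s)\jn}\mathcal S(s)\,ds,
\end{align*}
where $\Psi_0$ contains the data and $\mathcal N$. By \eqref{Str},
\begin{align*}
\|\jn^{-1}\Psi_0\|_{L^r([T,T_1];L^\infty)}\lesssim1+\|\mathcal N\|_{L^1([T,T_1];L^2)}.
\end{align*}
Let $\mathcal O_jg(x)=g(x)-g(2b(2^j)-x)$. This operator commutes with even Fourier multipliers. For $t\in I_j$, the function $w(t)$ is supported in $[b(2^j),\infty)$ and equals $\mathcal O_jw(t)$ there. Hence
\begin{align}\label{reflect}
\|w(t)\|_{L^\infty}\le2\|\jn^{-1}\Psi_0(t)\|_{L^\infty}+\sum_{l\le j}\|\jn^{-1}\mathcal O_jd_l(t)\|_{L^\infty}.
\end{align}
Write $n=j-l$. For $s\in I_l$ we have $|b(s)-b(2^j)|\lesssim n+1$. By \eqref{Psi} and Lemma \ref{odd},
\begin{align}\label{loss}
\|\mathcal O_jd_l\|_{L^\infty_tL^2_x}+\|\jn^{-1}\mathcal O_jd_l\|_{L^4_tL^\infty_x}\lesssim(n+1)^2\Gamma_l.
\end{align}
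If $n\ge2$, then $t-s\ge2^{j-1}$ for $t\in I_j$ and $s\in I_l$. Also $\int_{I_l}\|\mathcal S\|_{L^1}\lesssim2^{l/2}\Gamma_l$. We use \eqref{disp} for frequencies below $\Lambda=2^{n/4}$, and the Sobolev inequality with \eqref{loss} above $\Lambda$. For $t\in I_j$ this gives
\begin{align*}
\|\jn^{-1}\mathcal O_jd_l(t)\|_{L^\infty}\lesssim\big(\Lambda^{3/2}2^{-n/2}+\Lambda^{-1/2}(n+1)^2\big)\Gamma_l\lesssim(n+1)^22^{-n/8}\Gamma_l.
\end{align*}
For $n\le1$ the final bound follows directly from \eqref{loss}. Interpolating,
\begin{align*}
\|\jn^{-1}\mathcal O_jd_l\|_{L^r(I_j;L^\infty)}\lesssim(n+1)^22^{-\frac n8(1-\frac4r)}\Gamma_l.
\end{align*}
The coefficient is summable in $n$ because $r>4$. By Young's inequality for sequences, the sum in \eqref{reflect} has $L^r_t$ norm at most $C\|(\Gamma_l)\|_{\ell^2}\lesssim1$. Thus $\Sigma(T_1)=\|w\|_{L^r([T,T_1];L^\infty)}$ satisfies, by \eqref{Sbound},
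\begin{align*}
\Sigma(T_1)\le C+C\delta^{\bar r-r}\Sigma(T_1)^r.
\end{align*}
Since $\Sigma$ is continuous and $\Sigma(T)=0$, we get $\Sigma\le2C$ for $\delta$ small. The bound on $\mathcal N$ follows.
\end{proof}

\subsection{The exterior parts}
In this subsection and the next, $T'=\infty$ and $X\to0$. We first show that no energy accumulates at zero frequency. Let $\mathcal G_\lambda=\lambda^2(\lambda^2-\partial_x^2)^{-1}$, which is the convolution with $\frac\lambda2e^{-\lambda|x|}$.

\begin{lemma}\label{low}
We have $\displaystyle\lim_{\lambda\to0}\limsup_{t\to\infty}\langle\mathcal G_\lambda\vec w(t),\vec w(t)\rangle_\cH=0$.
\end{lemma}

\begin{proof}
Let $0<\lambda\le\omega/2$. All constants are independent of $\lambda$. We work in the variables $(t,y)$, which adds $b'\partial_y\vec w$ to the right side of \eqref{weq}. For $g$ supported in $\{y\ge0\}$, write $\mathsf Lg=\int e^{-\lambda y}g\,dy$. The functions $\alpha_1=\mathsf Lw$ and $\alpha_2=\mathsf Lv$ are $O(\lambda^{-1/2})$ and satisfy
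\begin{align}\label{alpha}
\begin{aligned}
\alpha_1'&=\alpha_2+b'\lambda\alpha_1+\mathsf LS_1,\\
\alpha_2'&=-(1-\lambda^2)\alpha_1+b'\lambda\alpha_2+\mathsf L(S_2+\mathcal N).
\end{aligned}
\end{align}
Moreover $|\mathsf LS_1|+|\mathsf LS_2|\lesssim\Gamma$ and $|\mathsf L\mathcal N|\lesssim\lambda^{-1/2}\|\mathcal N\|_{L^2}$.

\emph{Step 1.} We claim that
\begin{align}\label{alphabound}
\int_T^\infty\lambda^4(\alpha_1^2+\alpha_2^2)\,dt\lesssim1.
\end{align}
Let $\psi=1-e^{-\lambda y}$ and $\tilde w=e^{-\lambda y/2}w$. The virial computation gives
\begin{align*}
\frac d{dt}\int\big(\psi\partial_yw+\tfrac12\psi'w\big)v
&=-\lambda\|\partial_y\tilde w\|_{L^2}^2-b'\lambda\int e^{-\lambda y/2}v\,\partial_y\tilde w\\
&\quad+O(\Gamma^2+\|\mathcal N\|_{L^2}).
\end{align*}
Since $b'\in L^2(T,\infty)$, it follows that $\int_T^\infty\lambda\|\partial_y\tilde w\|_{L^2}^2dt\lesssim1$. As $\tilde w(0)=0$, we have $\alpha_1=\frac2\lambda\int e^{-\lambda y/2}\partial_y\tilde w$, so $\lambda^4\alpha_1^2\le4\lambda\|\partial_y\tilde w\|_{L^2}^2$. Next, by \eqref{alpha},
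\begin{align*}
\lambda^4(\alpha_1\alpha_2)'\ge\tfrac12\lambda^4\alpha_2^2-C\big(\lambda^4\alpha_1^2+\Gamma^2+\|\mathcal N\|_{L^2}\big).
\end{align*}
Integrating proves \eqref{alphabound}.

\emph{Step 2.} Define
\begin{align*}
\mathcal M_\lambda=\langle\mathcal G_\lambda\vec w,\vec w\rangle_\cH-\frac\lambda2\big((1-\lambda^2)\alpha_1^2+\alpha_2^2\big).
\end{align*}
The operator $\mathcal G_\lambda$ commutes with translations and with $U(t)$, and $(1-\partial_y^2)\mathcal G_\lambda=(1-\lambda^2)\mathcal G_\lambda+\lambda^2$. Using \eqref{alpha}, we find
\begin{align*}
\mathcal M_\lambda'&=-b'\lambda^2\big((1-\lambda^2)\alpha_1^2+\alpha_2^2\big)+2(1-\lambda^2)\langle\mathcal G^D_\lambda w,S_1\rangle\\
&\quad+2\lambda^2\langle w,S_1\rangle+2\langle\mathcal G^D_\lambda v,S_2+\mathcal N\rangle,
\end{align*}
where, for $y\ge0$,
\begin{align*}
\mathcal G^D_\lambda g(y)&=\mathcal G_\lambda g(y)-\frac\lambda2e^{-\lambda y}\mathsf Lg\\
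&=\lambda\sinh(\lambda y)\,\mathsf Lg-\lambda\int_0^y\sinh(\lambda(y-y'))g(y')\,dy'.
\end{align*}
The first term of $\mathcal M_\lambda'$ is nonpositive, because $b'\ge0$. The two expressions for $\mathcal G^D_\lambda$ give, on the half-line,
\begin{align*}
\|\mathcal G^D_\lambda g\|_{L^2}\lesssim\|g\|_{L^2},\qquad\|e^{-2\omega y}\mathcal G^D_\lambda g\|_{L^2}\lesssim\lambda^2|\mathsf Lg|+\|e^{-\omega y}g\|_{L^2}.
\end{align*}
Hence $\mathcal M_\lambda'\le C\Gamma(\lambda^2|\alpha_1|+\lambda^2|\alpha_2|+\Gamma)+C\|\mathcal N\|_{L^2}$. By \eqref{alphabound}, for $t\ge s\ge T$,
\begin{align*}
\mathcal M_\lambda(t)\le\langle\mathcal G_\lambda\vec w(s),\vec w(s)\rangle_\cH+C\big(\|\Gamma\|_{L^2(s,\infty)}+\|\mathcal N\|_{L^1((s,\infty);L^2)}\big).
\end{align*}
For fixed $\lambda$, both $\alpha_1$ and $\alpha_2$ tend to $0$ as $t\to\infty$, since $X\to0$ and $\vec w$ is bounded. We let $t\to\infty$, then $\lambda\to0$, and finally $s\to\infty$.
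\end{proof}

\begin{proposition}\label{exterior}
$U(-t)\vec w_\pm(t)$ converges in $\cH$ as $t\to\infty$.
\end{proposition}

\begin{proof}
We have to show that $e^{it\jn}\Psi(t)$ converges in $L^2$. Let $\Pi$ be a Fourier multiplier with real symbol in $C_c^\infty(\R\setminus\{0\})$. The kernel of $e^{i\tau\jn}\Pi^2$ is bounded. By nonstationary phase it is $O(|\tau|^{-2})$ on $|x|\le c_\Pi|\tau|$. So it is $O(\langle\tau\rangle^{-2}\langle x\rangle^2)$ everywhere. We also have $|b(s)-b(s')|\lesssim\log(2+|s-s'|)$ and $\|\langle y\rangle^2\mathcal S\|_{L^1}\lesssim\Gamma$. Therefore
\begin{align*}
\Big\|\int_{t_1}^{t_2}e^{is\jn}\Pi\mathcal S(s)\,ds\Big\|_{L^2}^2
&\le C_\Pi\iint_{[t_1,t_2]^2}\frac{\log^2(2+|s-s'|)}{\langle s-s'\rangle^2}\Gamma(s)\Gamma(s')\,ds\,ds'\\
&\le C_\Pi'\int_{t_1}^{t_2}\Gamma^2.
\end{align*}
Together with $\mathcal N\in L^1_tL^2_x$, this shows that $\Pi e^{it\jn}\Psi(t)$ converges.

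For high frequencies, take an even $h\in C_c^\infty(-1,1)$ with $\int h=1$. For $\Lambda\ge1$ let $P_\Lambda g=g-\Lambda h(\Lambda\cdot)*g$. These operators are uniformly bounded on $\cH$, with or without the weight $e^{-\omega y}$. By \eqref{Sbound},
\begin{align*}
\frac d{dt}\|P_\Lambda\vec w\|_\cH^2=2\langle P_\Lambda^2\vec w,\vec S+(0,\mathcal N)\rangle_\cH=O(\Gamma^2+\|\mathcal N\|_{L^2}),
\end{align*}
uniformly in $\Lambda$. Integrating from a large fixed time, we get
\begin{align*}
\lim_{\Lambda\to\infty}\limsup_{t\to\infty}\|P_\Lambda\vec w(t)\|_\cH=0.
\end{align*}
By this and Lemma \ref{low}, $\limsup_t\|(1-\Pi)\Psi(t)\|_{L^2}$ can be made arbitrarily small by the choice of $\Pi$. Hence $e^{it\jn}\Psi(t)$ is Cauchy.
\end{proof}

\subsection{The interior part}

\begin{proposition}\label{interior}
We have $\|\vec w_0(t)\|_\cH\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
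Now let $(w,v)=\vec w_0$, which is supported in $|x|\le b(t)+1$. Since $\|w\|_{L^\infty}\le\delta$, we have $E(\vec w_0)\sim\|\vec w_0\|_\cH^2$. By Lemma \ref{cut},
\begin{align*}
\frac d{dt}E(\vec w_0)=-\int a(w)v^2+O(\Gamma^2).
\end{align*}
Thus $\int a(w)v^2$ is integrable in time and $E(\vec w_0)$ converges. It remains to show that $\liminf_t\|\vec w_0\|_\cH=0$.

Note that $\int a(w)(\partial_xw)^2\lesssim X+Y$ is also integrable in time. Let $\tilde A(s)=\int_0^ss'a(s')\,ds'$ and
\begin{align*}
I_1=\int\big(wv+\tilde A(w)\big),\qquad I_2=\int xv\,\partial_xw+\tfrac12I_1.
\end{align*}
Then $|I_1|\lesssim1$, $|I_2|\lesssim\log t$, and
\begin{align*}
I_1'&=\|v\|_{L^2}^2-\|w\|_{H^1}^2+\int wf(w)+O(\Gamma^2),\\
I_2'&=-\|\partial_xw\|_{L^2}^2+\int\big(\tfrac12wf(w)-F(w)\big)-\int x\,a(w)v\,\partial_xw+O(\Gamma^2\log t).
\end{align*}
By the Gagliardo--Nirenberg inequality, $\int|w|^{p+1}\lesssim\delta^{p-5}\|w\|_{L^2}^4\|\partial_xw\|_{L^2}^2$. The second identity therefore gives $\int_t^{2t}\|\partial_xw\|_{L^2}^2\lesssim\log t$. By the Poincar\'e inequality and the first identity,
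\begin{align*}
\int_t^{2t}\|\vec w_0\|_\cH^2\lesssim\log^3t=o(t).
\end{align*}
This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Apply Proposition \ref{soft}. If $K=0$, then $\|u\|_{L^\infty}\to0$, and $\vec u$ itself solves \eqref{weq} with $\vec S=0$. By \eqref{Str} and the continuity argument in Proposition \ref{strichartz}, $\mathcal N\in L^1_tL^2_x$ for large times. So $U(-t)\vec u(t)$ converges.

If $K\ge1$, Proposition \ref{centers} (2) shows that $X\to0$, that $z_k-\ell_k$ is bounded, and that $\|R-R_*\|_{H^1}\to0$. After increasing $T$, the results of this section apply. Since
\begin{align*}
\vec u=(R,0)+\vec w_++\vec w_-+\vec w_0,
\end{align*}
Propositions \ref{exterior} and \ref{interior} give \eqref{resolution}. \qed

\begin{remark}\label{weak}
If the centers are $O(\log t)$, then $U(-t)(R(t),0)\rightharpoonup0$ in $\cH$. To see this, test against data with Fourier transform in $C_c^\infty(\R\setminus\{0\})$. Hence $\vec\varphi$ is the weak limit of $U(-t)\vec u(t)$, and it is unique.
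\end{remark}

\section{Solitary waves with prescribed radiation}

\subsection{The unstable direction}

\begin{lemma}\label{coercive}
There exist $\nu>0$ and an even $\phi\in H^2$ with $\|\phi\|_{L^2}=1$, $|\phi|+|\phi'|\lesssim e^{-|x|}$ and $\mathcal L\phi=-\nu(\nu+a(Q))\phi$. Let $\phi_k=\phi(\cdot-z_k)$. If $\Theta$ is small, then for all $\vec h=(h_1,h_2)\in\cH$,
\begin{align*}
\|\vec h\|_\cH^2-\int f'(R)h_1^2\ge c\|\vec h\|_\cH^2-C\sum_k\big(\langle h_2+(\nu+a(Q_k))h_1,\phi_k\rangle^2+\langle h_1,Z_k\rangle^2\big).
\end{align*}
\end{lemma}

\begin{proof}
The bottom of the spectrum of $\mathcal L+\nu a(Q)+\nu^2$ is continuous in $\nu$, negative at $\nu=0$ and positive for large $\nu$. Let $\nu$ be a zero and $\phi$ the corresponding ground state. Put $\phi^*=(\nu+a(Q))\phi$ and $m=\langle\phi^*,\phi\rangle$. Then $m>\nu$.

Consider one wave centered at $0$, and suppose that both scalar products in the sum vanish. Write $h_1=\lambda\phi+h^\perp$ with $\langle h^\perp,\phi^*\rangle=0$. Then $\langle h^\perp,\mathcal L\phi\rangle=0$. Since $\langle\mathcal L\phi,\phi\rangle<0$ and $\mathcal L$ has only one negative direction, $\langle\mathcal Lh^\perp,h^\perp\rangle\ge0$, with equality only if $h^\perp\in\R Q'$. Moreover $\langle h_2,\phi\rangle=-\lambda m$. Therefore
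\begin{align*}
\langle\mathcal Lh_1,h_1\rangle+\|h_2\|_{L^2}^2\ge\lambda^2m(m-\nu)+\langle\mathcal Lh^\perp,h^\perp\rangle.
\end{align*}
If the left side vanishes, then $\lambda=0$, $h_2=0$ and $h_1\in\R Q'$, so $h_1=0$. The form is thus positive definite on this subspace. It is a compact perturbation of $\|\vec h\|_\cH^2$, so it is coercive there. This proves the inequality for $K=1$.

For general $K$, take a partition $\sum_k\chi_k^2=1$ with $\chi_k=1$ on $|x-z_k|\le\frac14\min_jg_j$ and $|\chi_k'|\lesssim1/\min_jg_j$. Apply the case $K=1$ to each $\chi_k\vec h$ and sum. The localization errors are a small multiple of $\|\vec h\|_\cH^2$ when $\Theta$ is small.
\end{proof}

Under \eqref{H}, set $\beta_k=\langle\eta+(\nu+a(Q_k))\e,\phi_k\rangle$. By parity, $\langle Q',\phi^*\rangle=0$. So \eqref{system}, \eqref{quad} and \eqref{zp} give
\begin{align}\label{beta}
\beta_k'=\nu\beta_k+O(X+\Theta).
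\end{align}

\subsection{Proof of Theorem \ref{existence}}
It suffices to approximate data $\vec\varphi$ whose Fourier transform lies in $C_c^\infty(\R\setminus\{0\})$. Let $\vec u_L=(u_L,\partial_tu_L)=U(t)\vec\varphi$. For $t\ge2$, the function $u_L$ and its first derivatives are $O(t^{-1/2})$ uniformly in $x$. They are $O(t^{-3})$ on $|x|\le\vartheta t$, for some $\vartheta>0$.

We choose, in this order, a large constant $C_1$, a small $d>0$ and a large $T$. The symbol $o(1)$ denotes quantities that tend to $0$ as $T\to\infty$, uniformly in $t\ge T$. We write the proof for $K\ge1$. For $K=0$ the same estimates hold with $R=0$ and $\vec w_+=\vec u$, and there is no parameter to select.

Let $\sigma_k=\sigma(-1)^k$. For $\lambda\in\R^K$, consider the data
\begin{align*}
\vec u(T)=\vec u_L(T)+\sum_k\big(\sigma_kQ(\cdot-\ell_k(T)),\ \lambda_k\phi(\cdot-\ell_k(T))\big).
\end{align*}
The modulated centers $z_k(T)=\ell_k(T)+o(1)$ do not depend on $\lambda$. The map $\lambda\mapsto\beta(T)$ is affine and tends to the identity as $T\to\infty$. So we can use $\beta(T)$, in the closed ball of radius $d$, as the parameter.

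Put $\vec h=(\e,\eta)-\vec u_L$. Then $\|\vec h(T)\|_\cH\lesssim d+o(1)$ and $\Theta(T)=o(1)$. Let $T_*$ be the supremum of the times up to which the solution and its modulated decomposition exist and satisfy
\begin{align}\label{bootstrap}
\|\vec h\|_\cH^2+\Theta\le C_1d^2,\qquad|\beta|\le d.
\end{align}
On $[T,T_*)$, \eqref{H} holds with $M$ independent of $C_1,d,T$ and with $\delta$ as small as we wish. By Proposition \ref{centers} (1), $|z_k-\ell_k|\lesssim1$. Hence Proposition \ref{strichartz} applies. Also $X\lesssim\|\vec h\|_\cH^2+o(1)$, because the centers lie well inside $|x|\le\vartheta t$.

\emph{Step 1: orthogonality to the free wave.} We have
\begin{align*}
\frac d{dt}\langle\vec u,\vec u_L\rangle_\cH=\int\big(f(u)-a(u)\partial_tu\big)\partial_tu_L.
\end{align*}
The region $|x|\le\vartheta t$ contributes $O(t^{-2})$. In the complement, $R$ is exponentially small in $t$ and $(\e,\eta)=\vec w_\pm$. Therefore the derivative is
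\begin{align*}
O\Big(t^{-2}+t^{-1/2}\sum_\pm\|w_\pm\|_{L^\infty}^{r-1}\Big).
\end{align*}
By H\"older's inequality and Proposition \ref{strichartz}, its integral is $O(T^{\frac1r-\frac12})$. Now $\langle(R,0),\vec u_L\rangle_\cH=o(1)$, the norm $\|\vec u_L\|_\cH$ is constant, and $\langle\vec h(T),\vec u_L(T)\rangle_\cH=o(1)$. Hence $\langle\vec h,\vec u_L\rangle_\cH=o(1)$ on $[T,T_*)$.

\emph{Step 2: the energy estimate.} By Step 1, $\|u_L\|_{L^\infty}=o(1)$, \eqref{ER} and the alternation of the signs,
\begin{align*}
E(\vec u)&=KE(Q,0)+\tfrac12\|\vec\varphi\|_\cH^2+2c_Q^2\Theta+\frac12\Big(\|\vec h\|_\cH^2-\int f'(R)h_1^2\Big)\\
&\quad+O\big((C_1d^2)^\theta\big)+o(1).
\end{align*}
We use $E(\vec u(t))\le E(\vec u(T))$ and Lemma \ref{coercive}. The scalar products in that lemma are $\beta_k+o(1)$ and $o(1)$. Thus
\begin{align*}
\|\vec h\|_\cH^2+\Theta\le C_2d^2+C_2(C_1d^2)^\theta+o(1),
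\end{align*}
with $C_2$ independent of $C_1$. For $C_1\ge4C_2$, $d$ small and $T$ large, this strictly improves the first bound in \eqref{bootstrap}.

\emph{Step 3: choice of the parameter.} If $T_*<\infty$, then $|\beta(T_*)|=d$ by Step 2. At any time when \eqref{bootstrap} holds and $|\beta|=d$, \eqref{beta} gives
\begin{align*}
(|\beta|^2)'\ge2\nu d^2-CC_1d^3-o(1)>0.
\end{align*}
Suppose $T_*<\infty$ for every parameter. By this transversality, $T_*$ depends continuously on $\beta(T)$, and $T_*=T$ when $|\beta(T)|=d$. Then $\beta(T)\mapsto\beta(T_*)$ is a retraction of the ball onto its boundary, which contradicts Brouwer's theorem.

So some solution is global and satisfies \eqref{bootstrap} for all $t\ge T$. By Theorem \ref{main} it satisfies \eqref{resolution} with some radiation $\vec\varphi_\infty$. Since $\|u-R\|_{L^\infty}$ is small, it has exactly $K$ solitary waves, with the signs $\sigma_k$. By Remark \ref{weak}, $\vec\varphi_\infty-\vec\varphi$ is the weak limit of $U(-t)\vec h(t)$. Hence $\|\vec\varphi_\infty-\vec\varphi\|_\cH^2\le C_1d^2$. As $d$ is arbitrarily small, the theorem follows. \qed

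\end{document}
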